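\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cH}{\mathcal H}
\newcommand{\sd}{\mathbin{\triangle}}
\title{From perfect matchings to $T$-joins with stable interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a randomized quasipolynomial-time approximation scheme for weighted $T$-joins in arbitrary graphs, where each vertex carries a positive interaction of bounded ratio whose generating polynomial has the half-plane property. The edge weights are unrestricted. Perfect matchings arise as a limit of the case without interactions, but in general the alternating-cycle exchanges behind their FPRAS are unavailable. Our algorithm uses no Markov chain. It finds a balanced cut from two-hole ratios and counts across the cut by extrapolation and importance sampling. As a consequence, we determine the threshold between quasipolynomial approximability and NP-hardness for the eight-vertex model with eight positive weights and arbitrary external fields. We also show that log-concavity, which suffices for matroid intersection, does not suffice on nonbipartite networks.
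\end{abstract}

\section{Introduction}\label{sec:intro}
A $T$-join of a graph is a set of edges whose odd-degree vertices are exactly those of $T$. When $T$ contains every vertex and the edge weights tend to zero, the leading $T$-joins are the perfect matchings, if any exist. Jerrum and Sinclair~\cite{JS} approximated their number under a polynomial bound on the ratio of near-perfect to perfect matchings. Jerrum, Sinclair, and Vigoda~\cite{JSV} dispensed with this bound on bipartite graphs. OpenAI~\cite{OpenAI} dispensed with it on all graphs, and Liu and Meng~\cite{LM} shortened that proof. Which other local constraints can be counted on arbitrary graphs without such a bound?

The natural setting is that of Holant problems. Each vertex carries a nonnegative function of its incident edges, called a signature. The partition function sums, over all edge sets, the product of the signature values and the edge weights. The proofs in~\cite{OpenAI,LM} exchange an alternating cycle between two configurations while preserving the product of their weights. McQuillan~\cite{McQ} called the signatures that admit such exchanges \emph{windable}. Chen and Liu~\cite{ChenLiu} reached nonwindable signatures through log-concavity, obtaining an FPRAS for common bases of two matroids and for the six-vertex model. Their method pairs two log-concave weight functions, and so requires a bipartite structure.

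The eight-vertex model lies outside both methods. Its four parameters $a,b,c,d$ are in the \emph{disordered region} if none exceeds the sum of the other three. Cai, Liu, Lu, and Yu~\cite{CLLY} proved that approximation is NP-hard outside this region. Windability requires the stronger condition that none of $a^2,b^2,c^2,d^2$ exceeds the sum of the other three. Under that condition, Cai and Liu~\cite{CL} reduced the model to perfect matchings. Parameters such as $(5,2,2,2)$ fall between the two regions. External fields add a second difficulty, since configurations with two defects can then outweigh the valid ones by an exponential factor.

We work with the property behind the Lee--Yang and Heilmann--Lieb theorems~\cite{HL,LS,COSW,Wagner}. A polynomial is \emph{stable} if it does not vanish when all its variables have positive real part. This is also called the half-plane property. A function $\varphi$ on the subsets of a finite set is stable if $\sum_S\varphi(S)x^S$ is stable. Algorithms based on zero-free regions, whether by interpolation~\cite{Barvinok} or by sampling~\cite{AASV}, have exponents that grow as the target approaches the boundary of the region. Hard parity constraints put the target on that boundary. Wong, Bravyi, Gosset, and Liu~\cite{WBGL} study the related question of whether Lee--Yang tensors are computationally easy.

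An \emph{instance} consists of a loopless multigraph $(V,E)$, a set $T\subseteq V$, and positive rational weights $\lambda_e$. Each vertex $v$ also has a set $A_v$ of incident edges, called \emph{active} at $v$, and a positive rational stable function $\varphi_v$ on the subsets of $A_v$, given by its table. Write $\partial J$ for the set of odd-degree vertices of $J\subseteq E$, and put
\begin{equation}\label{eq:Z}
 w(J)=\prod_{e\in J}\lambda_e\prod_{v\in V}\varphi_v(J\cap A_v),\qquad
 Z=\sum_{J:\,\partial J=T}w(J),\qquad
 \rho=\max_v\frac{\max\varphi_v}{\min\varphi_v}.
\end{equation}

\begin{theorem}\label{thm:main}
There is a randomized algorithm which, given an instance of bit length $L$ and $0<\varepsilon<1$, returns $\widehat Z$ with $(1-\varepsilon)Z\le\widehat Z\le(1+\varepsilon)Z$ with probability at least $3/4$. Its worst-case bit running time is $\exp\bigl(O(\log^3(L\rho/\varepsilon))\bigr)$.
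\end{theorem}

The edge weights may be exponentially large or small. The theorem covers every edge-weighted Holant problem over a fixed finite set of stable signatures, each supported on exactly one full parity class. Indeed, let $f$ be such a signature, with generating polynomial $F$. The coefficients of
\begin{equation}\label{eq:extension}
 (1+x_1)F(1,x_2,\ldots,x_r)
\end{equation}
form a positive stable function that agrees with $f$ on that parity class, and $T$ enforces the parity.

For the eight-vertex model, fix a positive rational function $f$ on the eight even subsets of $\{1,2,3,4\}$. The input is a $4$-regular multigraph with numbered half-edges at each vertex, together with a positive weight, or \emph{field}, for each direction of each edge. We sum over orientations with even in-degrees. Each vertex contributes the value of $f$ on its incoming half-edges, and each edge contributes the weight of its direction. Put
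\[
 a^2=f(\varnothing)f(1234),\quad b^2=f(12)f(34),\quad
 c^2=f(13)f(24),\quad d^2=f(14)f(23),
\]
with $a,b,c,d>0$.

\begin{theorem}\label{thm:eight}
If none of $a,b,c,d$ exceeds the sum of the other three, the eight-vertex model with arbitrary fields has a randomized approximation scheme running in time $\exp(O(\log^3(L/\varepsilon)))$. Otherwise it is NP-hard to approximate.
\end{theorem}

The hardness half follows from~\cite{CLLY}. The algorithm matches it at every positive parameter value. In Proposition~\ref{prop:hard}, we also exhibit a log-concave signature for which nonbipartite networks are NP-hard to approximate.

We fall short of an FPRAS. For perfect matchings alone, Theorem~\ref{thm:main} is weaker than~\cite{OpenAI}. Our proof also needs the interactions to be positive, and does not cover stable signatures with arbitrary supports.

To describe the algorithm, call a vertex a \emph{hole} when its parity constraint is reversed. Suppose that we know every two-hole ratio within a polynomial factor. We assign each vertex a hole weight small enough to keep holes rare. An edge is \emph{heavy} if its weight far exceeds the product of the hole weights at its ends. A four-hole inequality shows that two holes in one component of heavy edges are much rarer than our choice of weights requires. If that component contains most of the vertices, we can raise its hole weights at the expense of the others. When no improvement remains, every heavy component contains at most half the vertices. The inequality is propagated along heavy paths by adapting OpenAI's strong-path argument, as presented in~\cite[Lemma 4.1]{LM}.

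We next allow the edges between components to break into half-edges. At one end of a polynomial range of breaking strengths, the partition function is close to $Z$. At the other end it nearly factors over the components. Stability lets us extrapolate through a constant factor of this range, in the spirit of Barvinok's method~\cite{Barvinok}, with a polynomial loss of accuracy. Importance sampling then restores the accuracy. This use of self-reducibility to improve rough estimates goes back to Sinclair and Jerrum~\cite{SJ}. Logarithmically many alternations cross the whole range.

Finally, we learn the two-hole ratios by adding a virtual edge between every two vertices. This follows OpenAI's idea of completion~\cite{OpenAI,LM}, but we tune the virtual weights by a barrier potential.

Section~\ref{sec:holes} proves the hole inequalities. Section~\ref{sec:cut} constructs the cut, and Section~\ref{sec:across} counts across it. Section~\ref{sec:completion} gives the completion and proves Theorem~\ref{thm:main}. Section~\ref{sec:eight} treats the eight-vertex model and log-concavity. Appendix~\ref{app:precision} deals with rounding.

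\section{Stability and holes}\label{sec:holes}
Let $\cH$ be the class of polynomials that are stable or identically zero. It is closed under products, differentiation, identification of variables, positive rescaling of a variable, and setting a variable to a nonnegative number. If $p\in\cH$ is affine in $x$, then $x\,p|_{x\to1/x}\in\cH$. These facts are standard~\cite{COSW}. The next two are also known~\cite{HL,LS,COSW}, and we include their short proofs.

\begin{lemma}\label{lem:closure}
Let $p\in\cH$.
\begin{enumerate}
\item If $p$ is affine in $x$ and in $y$, and $\lambda\ge0$, then $(1+\lambda\partial_x\partial_y)p\in\cH$.
\item If $p$ has real coefficients, its even and odd parts by total degree belong to $\cH$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first assertion, we may assume that $q=\partial_yp$ is nonzero, hence stable. Since $q$ is affine in $x$, we have $\operatorname{Re}(\partial_xq/q)\ge0$ when all variables have positive real part. Replacing $y$ by $y+\lambda\partial_xq/q$ therefore keeps $y$ in the right half-plane. It changes the value $p$ to $p+\lambda\partial_x\partial_yp$, which is consequently nonzero.

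For the second, assume $p\ne0$ and write $z=\xi+\mathrm i\zeta$ with real vectors $\xi>0$ and $\zeta$. The zeros of $s\mapsto p(s\xi+\mathrm i\zeta)$ have nonpositive real part. Thus
\[
 |p(-z)|=|p(-\xi+\mathrm i\zeta)|\le|p(z)|.
\]
By the maximum principle, either the inequality is everywhere strict or $p(-z)/p(z)$ is constant. In the first case both $p(z)\pm p(-z)$ are stable. In the second, $p$ is already even or odd.
\end{proof}

Fix an instance, and put $N=|V|$. We have $Z>0$ exactly when every connected component contains an even number of vertices of $T$. Thus $Z=0$ can be detected deterministically.

We may assume that every $\lambda_e\le1$. If $e=uv$ has larger weight, substitute $J\sd\{e\}$ for $J$. This replaces $T$ by $T\sd\{u,v\}$ and $\lambda_e$ by $1/\lambda_e$, and complements one coordinate of each affected table. It preserves stability and $\rho$, and divides $Z$ by the known factor $\lambda_e$.

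For a hole set $U\subseteq V$, define
\[
 Z(U)=\sum_{J:\,\partial J=T\sd U}w(J).
\]
We omit braces, so that $Z(uv)=Z(\{u,v\})$. Introduce a variable $x_{v,e}$ for each half-edge and a variable $y_v$ for each vertex. Let $p_v$ be the odd part, if $v\in T$, and otherwise the even part, of
\[
 (1+y_v)\Bigl(\sum_{S\subseteq A_v}\varphi_v(S)\prod_{e\in S}x_{v,e}\Bigr)
 \prod_{e\ni v,\ e\notin A_v}(1+x_{v,e}).
\]
Lemma~\ref{lem:closure} gives
\begin{equation}\label{eq:Q}
 Q=\prod_{e=uv}(1+\lambda_e\partial_{x_{u,e}}\partial_{x_{v,e}})\prod_vp_v\in\cH,
 \qquad Q|_{x=0}=\sum_UZ(U)y^U.
\end{equation}

\begin{lemma}\label{lem:holes}
For every edge $e=uv$ and every $U\subseteq V$,
\begin{equation}\label{eq:toggle}
 Z(U\sd\{u,v\})\ge\lambda_e\rho^{-2}Z(U).
\end{equation}
The factor $\rho^{-2}$ can be omitted if $e$ is active at neither end. If the graph is connected and $Z>0$, then any four distinct vertices satisfy
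\begin{equation}\label{eq:four}
 \sqrt{Z(zv)Z(uw)}\le\sqrt{Z(zu)Z(vw)}+\sqrt{Z(zw)Z(uv)}+\sqrt{Z\cdot Z(zuvw)}.
\end{equation}
\end{lemma}
\begin{proof}
The bijection $J\mapsto J\sd\{e\}$ multiplies the edge weight by $\lambda_e^{\pm1}\ge\lambda_e$. It changes at most two interaction values. This proves~\eqref{eq:toggle}.

For~\eqref{eq:four}, put $R=\{z,u,v,w\}$ and $F(U)=Z(U\sd\{z,v\})$ for $U\subseteq R$. These values are positive for even $|U|$ and zero for odd $|U|$. Applying~\eqref{eq:Q} with $T\sd\{z,v\}$ in place of $T$ shows that $F$ is stable.

Choose positive $s_i$, $i\in R$, with product one and with $s^UF(U)=s^{R\setminus U}F(R\setminus U)$ whenever $|U|=2$. These are four independent linear conditions on the $\log s_i$. Substituting $y_i=s_it$ gives the stable polynomial
\[
 F(\varnothing)+2\Sigma t^2+F(R)t^4,
\]
where $\Sigma$ is the right side of~\eqref{eq:four}. It is even, so its zeros are purely imaginary. Its discriminant as a quadratic in $t^2$ is therefore nonnegative. Hence $\Sigma^2\ge F(\varnothing)F(R)$, as required.
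\end{proof}

Inequality~\eqref{eq:four} is a four-variable form of the approximate exchange inequality for stable polynomials~\cite{ALOVV}. It replaces the alternating-path inequality of~\cite{OpenAI,LM}, which has no square roots and can fail here.

\section{A balanced cut}\label{sec:cut}
Suppose $Z>0$ and $\Lambda\ge1$. A \emph{$\Lambda$-cut} consists of numbers $0<\theta_v\le1$ and a partition of $V$ into parts of size at most $N/2$, such that
\begin{align}
 \theta_u\theta_vZ(uv)&\le\Lambda Z&&\text{for all }u\ne v,\label{eq:cut-holes}\\
 \lambda_e&\le\Lambda\theta_u\theta_v&&\text{for every edge }e=uv\text{ between different parts}.\label{eq:cut-edges}
\end{align}
Write $g(U)=Z(U)/Z$. The next theorem constructs a cut from rough values of the two-hole ratios.

\begin{theorem}\label{thm:cut}
Let the graph be connected, with $N\ge2$ and $Z>0$. Suppose we are given $\Gamma\ge1$ and powers of two $\alpha_{uv}\le1$ satisfying
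\begin{equation}\label{eq:rough}
 \Gamma^{-1}\le\alpha_{uv}g(uv)\le1\qquad(u\ne v).
\end{equation}
Then a $\Lambda$-cut with $\Lambda=16\rho^2\Gamma^3N^2$ can be found in deterministic polynomial time. It satisfies the stronger bound $\theta_u\theta_vZ(uv)\le Z$.
\end{theorem}

Call $\theta$ \emph{feasible} if its entries are powers of two, $\theta_v\le1$, and $\theta_u\theta_v\le\alpha_{uv}$ for all $u\ne v$. Call it \emph{maximal} if, in addition, no single entry can be doubled feasibly. An edge $e=uv$ is \emph{heavy} if $\lambda_e>\Lambda\theta_u\theta_v$.

\begin{lemma}\label{lem:heavy}
Let $\theta$ be maximal. Every endpoint $v$ of a heavy edge has $\theta_v\le1/2$. Any two distinct vertices $z,v$ joined by a path of heavy edges have $\theta_z\theta_v\le\alpha_{zv}/4$.
\end{lemma}
\begin{proof}
Put
\[
 h(U)=g(U)\prod_{v\in U}\theta_v,\qquad r_v=\max_{w\ne v}h(vw),\qquad
 \eta=\frac{\rho}{\sqrt\Lambda}=\frac1{4\Gamma^{3/2}N}.
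\]
Feasibility gives $r_v\le1$. If $\theta_v<1$, maximality gives a vertex $w$ with $\theta_v\theta_w=\alpha_{vw}$. Then $r_v\ge1/\Gamma$ by~\eqref{eq:rough}. For a heavy edge $uv$, inequality~\eqref{eq:toggle} gives
\begin{equation}\label{eq:heavy}
 h(U\cup\{u,v\})\le\eta^2h(U)\qquad\text{whenever }u,v\notin U.
\end{equation}
In particular, $h(uv)\le\eta^2<1/\Gamma$.

Since $\lambda_e\le1$, at least one endpoint of a heavy edge $e=uv$ has weight below one, say $\theta_v<1$. Choose $w$ with $h(vw)\ge1/\Gamma$. Then $w\ne u$. If $\theta_u=1$, we obtain from~\eqref{eq:toggle}
\[
 h(uw)=\theta_wg(uw)\ge\lambda_e\rho^{-2}\theta_wg(vw)
 >\eta^{-2}h(vw)>1,
\]
a contradiction. This proves the first assertion. It also shows that $r_v\ge1/\Gamma$ at every endpoint of a heavy edge.

Now take a simple heavy path $z=v_0,v_1,\ldots,v_\ell$, and put $D_j=\sqrt{h(zv_j)/r_{v_j}}$ for $j\ge1$. We prove that $D_j\le2\eta\Gamma j$. The case $j=1$ follows from~\eqref{eq:heavy}.

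For the induction step, write $u=v_j$ and $v=v_{j+1}$, and choose $w$ with $h(uw)=r_u$. We have $w\ne v$ because $h(uv)<1/\Gamma$. We have $w\ne z$ because $D_j\le2\eta\Gamma N<1$. Multiply~\eqref{eq:four} by $\sqrt{\theta_z\theta_u\theta_v\theta_w}/Z$ and use~\eqref{eq:heavy} on its last two terms. This gives
\[
 \sqrt{h(zv)r_u}\le\sqrt{h(zu)r_v}+2\eta.
\]
Division by $\sqrt{r_ur_v}\ge1/\Gamma$ yields $D_{j+1}\le D_j+2\eta\Gamma$. Finally,
\[
 \frac{\theta_z\theta_{v_\ell}}{\alpha_{zv_\ell}}
 \le\Gamma h(zv_\ell)\le\Gamma(2\eta\Gamma N)^2=\frac14.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Start with every $\theta_v$ equal to $\alpha_{\min}=\min\alpha_{uv}$. Double single entries until $\theta$ is maximal. If the heavy edges have a component $B$ with $|B|>N/2$, double $\theta$ on $B$, halve it outside $B$, and repeat.

Lemma~\ref{lem:heavy} shows that this move preserves feasibility within $B$. Products $\theta_u\theta_v$ with one end in $B$ are unchanged, and the remaining products decrease. Every move increases the nonpositive integer $\sum_v\log_2\theta_v$. There are therefore at most $N\log_2(1/\alpha_{\min})$ moves. At termination, take the heavy components as the parts. Feasibility and~\eqref{eq:rough} give the hole bound, and the definition of a heavy edge gives~\eqref{eq:cut-edges}.
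\end{proof}

\section{Counting across a cut}\label{sec:across}
A \emph{$\beta$-estimate} of $X\ge0$ is a number between $e^{-\beta}X$ and $e^\beta X$. All estimates below are required to succeed with probability at least $3/4$. A routine making at most $M$ calls repeats each call $O(\log M)$ times and takes the median. With probability at least $9/10$, all these medians are correct. In its analysis we may then replace incorrect answers by exact values.

\begin{theorem}\label{thm:across}
Let an instance with $Z>0$ and at most $m$ edges be given, where $m\ge2$, together with a $\Lambda$-cut. For $0<\varepsilon<1$, an $\varepsilon$-estimate of $Z$ can be computed using at most
\[
 \varepsilon^{-3}\exp\bigl(O(\log^2(mN\rho\Lambda))\bigr)
\]
calls to an estimator for smaller instances. Each call asks for accuracy $\beta\ge\varepsilon(mN)^{-O(1)}$ on an instance with at most $N/2+1$ vertices and $m$ edges. Its tables are constant or are restrictions of the given tables.
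\end{theorem}

\subsection{Breaking the crossing edges}
List the edges between different parts in a fixed order. A \emph{state} of such an edge $e=uv$ records whether each of its two half-edges is used. For $t\ge0$, give the four states the weights
\begin{equation}\label{eq:W}
 W_t(00)=1,\quad W_t(10)=t\theta_u,\quad W_t(01)=t\theta_v,\quad
 W_t(11)=\lambda_e+t^2\theta_u\theta_v.
\end{equation}
The weight of a sequence of states is the product of their weights.

If $\sigma$ assigns states to all crossing edges, let $Z_\sigma$ be the total weight of the choices of the remaining edges. Used half-edges count towards both the parity constraints and the interactions. Thus $Z_\sigma$ is a product of partition functions, one for each part, with $T$ adjusted and the tables restricted. Restrictions of positive stable functions are again positive and stable.

If $\sigma$ assigns states to an initial segment of the crossing edges, define
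\[
 P_\sigma(t)=\sum_\tau W_t(\tau)Z_{\sigma\tau},
\]
where $\tau$ ranges over assignments to the rest. Write $P$ for the polynomial with no states assigned. Define $\widetilde P_\sigma$ in the same way, but with $\lambda_e$ omitted from $W_t(11)$. Put
\[
 t_-=\frac1{2m\rho\Lambda},\qquad t_+=10m\Lambda.
\]

\begin{lemma}\label{lem:break}
The following hold for every $\sigma$.
\begin{enumerate}
\item $P_\sigma\in\cH$, and its degree is at most $2m$.
\item $P(0)=Z$ and $P(t_-)\le2Z$.
\item For $t>0$, we have $\widetilde P_\sigma(t)\le P_\sigma(t)\le e^{m\Lambda/t^2}\widetilde P_\sigma(t)$. Moreover, $\widetilde P_\sigma(t)$ is a product of at most $N$ partition functions of instances as in Theorem~\ref{thm:across}.
\end{enumerate}
\end{lemma}
\begin{proof}
In~\eqref{eq:Q}, omit the operators of the edges assigned by $\sigma$, and extract the coefficient specified by $\sigma$ in their half-edge variables. Set $x_{v,e}=t\theta_v$ on the other crossing half-edges, and set all remaining variables to zero. The result is $P_\sigma$. This proves the first assertion.

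Clearly $P(0)=Z$. Since $|T|$ is even, $P$ is even, so stability gives $P(t)=Z\prod_j(1+\kappa_jt^2)$ with $\kappa_j>0$. Its coefficient of $t^2$ is a sum over at most $2m^2$ pairs of crossing half-edges. A pair based at $u$ and $v$ contributes at most
\[
 \theta_u\theta_v\rho^2Z(\{u\}\sd\{v\}),
\]
because ignoring the two half-edges changes at most two interaction values. This is at most $\rho^2\Lambda Z$, by~\eqref{eq:cut-holes} if $u\ne v$ and by $\theta_u\le1$ otherwise. Hence $\sum_j\kappa_jt_-^2\le1/2$, proving the second assertion.

The inequalities in the third assertion follow edge by edge from~\eqref{eq:cut-edges}. Without $\lambda_e$, the weights~\eqref{eq:W} factor over the two half-edges, so $\widetilde P_\sigma$ factors over the parts. In each part, attach all unassigned crossing half-edges to one new vertex with no active edges. Give the edge arising at $v$ weight $t\theta_v$, and retain its active status at $v$. Put the new vertex in $T$ if this is needed to make the adjusted set $T$ even. Its parity constraint then follows from the others, so the resulting instance has the required partition function.
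\end{proof}

By the third assertion, we can test deterministically whether $P_\sigma$ vanishes identically. Both procedures below return zero in that case.

\subsection{Extrapolation and importance sampling}
We define two mutually recursive procedures for $t\ge t_-$. The procedure $\textsc{Coarse}(\sigma,t)$ returns a $1/(4m)$-estimate of $P_\sigma(t)$. The procedure $\textsc{Fine}(\sigma,t,\gamma)$ returns a $\gamma$-estimate, for any $0<\gamma<1$.

\paragraph{Restoring accuracy.}
To implement \textsc{Fine}, extend $\sigma$ one crossing edge at a time. At a partial assignment $\sigma'$, choose the next state $s$ with probability proportional to
\[
 W_t(s)\cdot\textsc{Coarse}(\sigma's,t).
\]
Let $\tau$ be the resulting completion of $\sigma$, and let $q$ be the product of the probabilities actually used. Consider
\begin{equation}\label{eq:trial}
 Y=W_t(\tau)Z_{\sigma\tau}/q.
\end{equation}
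Every state with positive continuation weight has positive probability. Backward induction, using $P_{\sigma'}(t)=\sum_sW_t(s)P_{\sigma's}(t)$, therefore gives $\mathbb EY=P_\sigma(t)$. Each transition probability is within a factor $e^{\pm1/(2m)}$ of its exact value. Leaving room for rounding, we obtain $0\le Y\le eP_\sigma(t)$.

Estimate each factor of $Z_{\sigma\tau}$ with accuracy $\gamma/(4N)$. By Chebyshev's inequality, the average of $O(\gamma^{-2})$ independent trials is a $\gamma$-estimate with probability at least $9/10$. Its accuracy is thus not limited by that of \textsc{Coarse}.

\paragraph{Decreasing the parameter.}
For $t\ge t_+$, implement \textsc{Coarse} by estimating each factor of $\widetilde P_\sigma(t)$ with accuracy $1/(8mN)$. Lemma~\ref{lem:break} bounds the total logarithmic error by $1/(8m)+1/(100m)$.

For $t<t_+$, put $H=\log P_\sigma$ and
\[
 k=\lceil\log_2(16m^2)\rceil,\qquad
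 t_j=t\Bigl(\frac54+\frac j{4k}\Bigr)\quad(0\le j\le k).
\]
Every zero of $P_\sigma$ has nonpositive real part. Factoring $P_\sigma$ therefore gives $|H^{(k+1)}(\xi)|\le2m\,k!\,\xi^{-k-1}$ for $\xi>0$. Let $\ell_j$ be the value at $t$ of the $j$th Lagrange basis polynomial for these nodes. Since $0<t_j-t\le t/2$, the interpolation remainder formula gives
\begin{equation}\label{eq:remainder}
 \Bigl|H(t)-\sum_j\ell_jH(t_j)\Bigr|\le m2^{-k}\le\frac1{16m}.
\end{equation}
The nodes have spacing $t/(4k)$, so
\[
 \sum_j|\ell_j|\le\sum_{j=0}^k\frac{(2k)^k}{j!\,(k-j)!}
 =\frac{(4k)^k}{k!}\le11^k.
\]
Call $\textsc{Fine}(\sigma,t_j,\gamma_0)$ at each node, with $\gamma_0=11^{-k}/(16m)=m^{-O(1)}$. Substitute the logarithms of the answers in~\eqref{eq:remainder} and exponentiate. The total logarithmic error is at most $1/(8m)$.

\begin{proof}[Proof of Theorem~\ref{thm:across}]
Generate trials as in \textsc{Fine}, starting from the empty assignment at $t=t_-$. Replace $W_{t_-}(\tau)$ in~\eqref{eq:trial} by $W_0(\tau)$. The new variable has mean $P(0)=Z$. Since $W_0\le W_{t_-}$, it is at most $eP(t_-)\le2eZ$. Thus $O(\varepsilon^{-2})$ trials, with factors estimated to accuracy $\varepsilon/(4N)$, suffice.

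Including median repetitions, each \textsc{Coarse} call makes $(mN)^{O(1)}$ calls to smaller instances or, through \textsc{Fine}, to further copies of \textsc{Coarse}. Those copies have parameter at least $5t/4$. The nesting depth is $O(\log(t_+/t_-))=O(\log(m\rho\Lambda))$, which gives the claimed number of calls.
\end{proof}

\section{Completion and recursion}\label{sec:completion}
It remains to find the numbers required in~\eqref{eq:rough}. Fix an instance with $N\ge5$ and $Z>0$, and suppose that we can estimate instances with at most $N/2+1$ vertices.

\subsection{Tuning the virtual edges}
Add a \emph{virtual} edge between every two vertices, active at neither end. Give it a weight $\alpha_{uv}\le1$ that is a power of two. Write $Z_\alpha$ and $g_\alpha$ for the partition function and hole ratios of this completed instance. Let $p_{uv}$ be the probability that its weighted random $T$-join contains the virtual edge $uv$.

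Let $X_0$ and $X_1$ be the total weights with hole sets $\varnothing$ and $\{u,v\}$ when this one edge is deleted. Then $Z_\alpha=X_0+\alpha_{uv}X_1$ and $Z_\alpha(uv)=X_1+\alpha_{uv}X_0$. Consequently,
\begin{equation}\label{eq:marginal}
 \alpha_{uv}g_\alpha(uv)=p_{uv}+\alpha_{uv}^2(1-p_{uv}).
\end{equation}
Put $K=100\binom N2$. Call $\alpha$ \emph{$c$-saturated} if every pair has $\alpha_{uv}=1$ or $p_{uv}\ge c/K$.

If $\alpha$ is $1/7$-saturated, then~\eqref{eq:marginal} gives~\eqref{eq:rough} with $\Gamma=7K$. Theorem~\ref{thm:cut} supplies a $\Lambda$-cut with $\Lambda=O(\rho^2N^8)$. Its stronger hole bound has the following consequence:
\begin{quote}
($*$) The same cut remains valid after virtual weights are lowered or virtual edges are deleted, provided the partition function stays at least $Z_\alpha/2$.
\end{quote}
Halving $\alpha_{uv}$ multiplies $Z_\alpha$ by $1-p_{uv}/2$. Two applications of Theorem~\ref{thm:across}, each with accuracy $1/(100K)$, therefore give an estimate $\widehat p_{uv}$ with
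\[
 |\widehat p_{uv}-p_{uv}|\le\frac1{10K}.
\]

Start with every $\alpha_{uv}=1$ and repeat the following round, always using fresh estimates for the current weights.
\begin{enumerate}
\item If every $\widehat p_{uv}<5/K$, stop. Otherwise halve the weight of one pair with $\widehat p_{uv}\ge5/K$.
\item Visit the pairs once in a fixed order. At each pair, double $\alpha_{uv}$ as long as $\alpha_{uv}<1$ and $\widehat p_{uv}<1/(2K)$.
\end{enumerate}

\begin{lemma}\label{lem:tune}
Suppose all estimates are correct. Then $\alpha$ is always $1/7$-saturated. The procedure makes at most $12K\log(Z_{\mathbf1}/Z)$ updates, where $Z_{\mathbf1}$ is the initial completed partition function. Throughout,
\[
 \sum_{\{u,v\}}\log(1/\alpha_{uv})\le K\log(Z_{\mathbf1}/Z),
\]
and at termination $Z\ge Z_\alpha/2$.
\end{lemma}
\begin{proof}
We show that every round begins $1/3$-saturated. This holds initially. Halving a weight reduces each marginal by at most a factor of two. The halved pair had marginal at least $4.9/K$, so the result is $1/6$-saturated.

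A pair is doubled only when $p_{uv}<0.6/K$, and afterwards $p_{uv}<1.2/K$. All the doublings of one pair during a visit therefore increase $Z_\alpha$ by a factor of at most $(1-1.2/K)^{-1}$. Over the whole second step, the increase is less than a factor of $1.1$. The quantities $p_{uv}Z_\alpha$ never decrease during this step. Thus $\alpha$ stays $1/7$-saturated. When the visit to a pair ends, either $\alpha_{uv}=1$ or $p_{uv}\ge0.4/K$. Since $0.4/1.1>1/3$, the next round begins $1/3$-saturated.

To bound the updates, use the potential
\[
 \Psi(\alpha)=\sum_{\{u,v\}}\log\alpha_{uv}-K\log Z_\alpha.
\]
A halving changes it by $-\log2-K\log(1-p_{uv}/2)>1$. A doubling changes it by $\log2-K\log(1+p_{uv})>0.09$. It starts at $-K\log Z_{\mathbf1}$, and $Z_\alpha\ge Z$. This proves both the update bound and the displayed inequality.

At termination every $p_{uv}<5.1/K$. By a union bound, the probability $Z/Z_\alpha$ of using no virtual edge exceeds $1/2$.
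\end{proof}

By ($*$), the final cut is valid for the original instance. One more application of Theorem~\ref{thm:across} estimates $Z$.

\subsection{The cost of the recursion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Return zero if $Z=0$, and otherwise normalize the edge weights to be at most one. For $N\ge5$, use the procedure just described and answer its calls recursively. For $N\le4$, compute $Z$ exactly. Each table has at most $L$ entries, so at most $4\log_2L$ edges are active at some endpoint. Enumerate their states, and sum over the other edges by dynamic programming on the parity vectors.

Put $n=L\rho/\varepsilon$. The number of vertices falls from $N$ to at most $N/2+1$, so the recursion has depth $O(\log n)$. Each level adds at most $\binom N2$ edges to an instance. Thus $m$, $\rho$, and $\Lambda$ remain $n^{O(1)}$ at every level. The required accuracy decreases by a factor of at most $n^{O(1)}$ per level, and stays at least $n^{-O(\log n)}$.

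Suppose the edge weights at some level have at most $B$ bits. Comparing the largest and smallest possible configuration weights gives
\[
 \log(Z_{\mathbf1}/Z)\le|E|+N^2+N\log\rho+\sum_e\log(1/\lambda_e)\le n^{O(1)}B.
\]
By Lemma~\ref{lem:tune} and the proof of Theorem~\ref{thm:cut}, the number of updates and the bit lengths of $\alpha$ and $\theta$ are at most $n^{O(1)}B$. Each parameter $t$ has $O(\log^2n)$ bits, after $\rho$ is rounded up to an integer. Hence $B\le n^{O(\log n)}$ throughout the recursion.

Theorem~\ref{thm:across} now bounds the number of recursive calls made by one instance, and its other work, by $\exp(O(\log^2n))$. Over $O(\log n)$ levels, the total is $\exp(O(\log^3n))$. Starting with logarithmic accuracy $\varepsilon/2$ gives the stated relative error.
\end{proof}

\section{The eight-vertex model}\label{sec:eight}
We first show that the disordered region consists of stable signatures. The calculation is of the type used by Suzuki and Fisher~\cite{SF} and Ruelle~\cite{Ruelle}.

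\begin{proof}[Proof of Theorem~\ref{thm:eight}]
Choose $s_1,\ldots,s_4>0$ such that $s^Sf(S)$ is invariant under complementation of $S$. As in Lemma~\ref{lem:holes}, these are four independent linear conditions on the logarithms. Up to a constant factor, the rescaled generating polynomial is
\[
 F=a(1+x_1x_2x_3x_4)+b(x_1x_2+x_3x_4)+c(x_1x_3+x_2x_4)+d(x_1x_4+x_2x_3).
\]
This is the zero-field eight-vertex signature.

Suppose one parameter exceeds the sum of the others. Cai, Liu, Lu, and Yu~\cite{CLLY} proved that the zero-field partition function on $4$-regular graphs is then NP-hard to approximate. Give each direction of an edge the field $s_i$, where $i$ is the number of its head half-edge. This reproduces the zero-field model up to a known factor. Rational approximations of the $s_i$ introduce arbitrarily small relative error, proving hardness.

Now suppose the parameters are in the disordered region. Put
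\[
 c_0=a+b+c+d,\quad c_1=a+b-c-d,\quad c_2=a-b+c-d,\quad c_3=a-b-c+d.
\]
The eight numbers $c_0\pm c_1\pm c_2\pm c_3$ are $4a,4b,4c,4d$ and the four numbers of the form $2(b+c+d-a)$. Hence $|c_1|+|c_2|+|c_3|\le c_0$.

The substitution $x_i=(1-z_i)/(1+z_i)$ maps the unit disk onto the right half-plane and gives
\[
 F\prod_i(1+z_i)=2(A+z_4A^*),
\]
where
\[
 A=c_0+c_1z_1z_2+c_2z_1z_3+c_3z_2z_3,\qquad
 A^*=c_0z_1z_2z_3+c_1z_3+c_2z_2+c_3z_1.
\]
If the coefficient inequality is strict, $A$ has no zero in the closed polydisk. Since $|A^*|=|A|$ on the torus, the maximum principle gives $|A^*|\le|A|$ inside. Thus $A+z_4A^*$ has no zero in the open polydisk. The equality case follows by slightly increasing $c_0$ and applying Hurwitz's theorem. Therefore $F$, and hence $f$, is stable.

Subdivide every edge, and let $T$ consist of the subdivision vertices. A $T$-join selects exactly one half of each original edge, which we regard as its head. Give that half the field of the corresponding direction. At each original vertex use the positive extension~\eqref{eq:extension} of $f$. The resulting instance has the required partition function and constant $\rho$, so Theorem~\ref{thm:main} applies.
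\end{proof}

The hardness half also shows that the log-concave signatures of~\cite{ChenLiu} cannot be connected arbitrarily. A binary \emph{exact-one} signature has generating polynomial $x+y$.

\begin{proposition}\label{prop:hard}
There is a six-variable signature with a homogeneous log-concave generating polynomial such that the edge-weighted Holant problem for it and the binary exact-one signature is NP-hard to approximate.
\end{proposition}
\begin{proof}
Define $q$ on the three-element subsets of $\{1,2,3,4,u,v\}$ by
\[
 q(1uv)=6,\quad q(234)=7,\quad q(juv)=q(1jk)=2,\quad q(1jw)=q(jkw)=4,
\]
where $j,k\in\{2,3,4\}$ are distinct and $w\in\{u,v\}$. Set $q=0$ on all other subsets. Its support is the set of bases of a uniform matroid. By Br\"and\'en and Huh~\cite{BH}, its generating polynomial is log-concave on the positive orthant if the Hessian of each first derivative has at most one positive eigenvalue.

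By symmetry it suffices to differentiate in $1$, $u$, and $2$. Group the remaining variables by their membership in $\{1\}$, $\{2,3,4\}$, and $\{u,v\}$. Each Hessian is negative definite on the vectors summing to zero in every group. These vectors are orthogonal, for that Hessian, to the group indicators. On the indicators, the three forms are
\[
 \begin{pmatrix}12&24\\24&12\end{pmatrix},\qquad
 \begin{pmatrix}0&12&6\\12&24&6\\6&6&0\end{pmatrix},\qquad
 \begin{pmatrix}0&4&8\\4&14&16\\8&16&4\end{pmatrix}.
\]
Each has a negative leading $2\times2$ minor, and the last two have determinants $0$ and $64$. Thus each has exactly one positive eigenvalue.

Join $u$ to $v$ by a unit-weight edge, and complement coordinate $1$ with an exact-one vertex. The resulting signature has $f(\varnothing)=6$, $f(1234)=7$, and value $2$ on every pair. Hence $a=\sqrt{42}>6=b+c+d$. Further exact-one vertices encode orientations and fields as above, so Theorem~\ref{thm:eight} gives hardness.
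\end{proof}

\appendix
\section{Finite precision}\label{app:precision}
In \textsc{Coarse}, evaluate each logarithm with additive error at most $\gamma_0$, and the final exponential with logarithmic error at most $1/(16m)$. Together with the previous bound $1/(8m)$, this gives total error at most $1/(4m)$.

In a trial, replace the transition probabilities by dyadic probabilities within a factor $e^{\pm1/(2m)}$, keeping zeros equal to zero. To do so, round all but the largest downwards with enough bits, and give the remainder to the largest. Use these rounded probabilities in $q$. The identity $\mathbb EY=P_\sigma(t)$ is unchanged, and the total distortion of $q$ is at most $e^{\pm1}$, as assumed in Section~\ref{sec:across}. Before averaging, round each trial to logarithmic error at most one tenth of the requested accuracy. All these operations take time polynomial in the bit lengths already bounded in Section~\ref{sec:completion}.

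Incorrect estimates could invalidate saturation or prolong the tuning. Impose in advance the bounds on updates, bit lengths, and running time proved above, and return zero if one is exceeded. No bound is exceeded when the estimates are correct. The running time guarantee therefore holds on every execution.

\end{document}
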